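# Looking inside a circuit helps: the scaled-down Rice theorem fails under standard assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2001 Barak, Goldreich, Impagliazzo, Rudich, Sahai, Vadhan and Yang proposed a complexity analogue of Rice's theorem, now called the Black-Box Hypothesis. It says that a property of Boolean functions that can be decided efficiently from a circuit can also be decided efficiently from oracle access and the circuit's size. We refute the nonuniform version assuming only one-way functions. We refute the original, uniform version assuming in addition that E requires exponential-size circuits. The counterexample is a total property, invariant under functional equivalence and decidable in deterministic polynomial time. On a samplable distribution, no efficient black-box algorithm decides it noticeably better than guessing.

## 1. Introduction

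Kavvos [Kav] develops a semantics in which a program is both a black box (its extension) and a white box (its intension), and asks what expressive power access to intensions provides. The sharpest form of that question is whether reading code helps with a task whose answer depends only on behaviour.

For decidability the answer is no, by Rice's theorem for partial functions and the Kreisel–Lacombe–Shoenfield theorem [KLS] for total ones. Hoyrup and Rojas [HR15] show more generally that a program adds only a bound on the Kolmogorov complexity of what it computes. Barak et al. [BGI+, §5] conjectured an analogue for efficient computation.

Write $[C]$ for the function computed by a circuit $C$. For a set $F$ of Boolean functions, let $L_F=\{C:[C]\in F\}$.

> **Black-Box Hypothesis (BBH).** If $L_F\in\mathsf{BPP}$, then some probabilistic polynomial-time algorithm decides whether $[C]\in F$ with error at most $1/3$, given only oracle access to $[C]$ and, in unary, the size and input length of $C$.

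In the *nonuniform* BBH, both algorithms may take polynomial advice.

### Previous results

- Barak et al. [BGI+] observed that BBH fails if $\mathsf{NP}\subseteq\mathsf{BPP}$. Assuming one-way functions, they refuted its extension to *promise problems*. They left BBH itself open.
- Bitansky and Paneth [BP] constructed unobfuscatable functions that tolerate approximate implementations. These again give promise problems.
- Impagliazzo, Kabanets, Kolokolova, McKenzie and Romani [IKKMR] proved that broad classes of counterexamples to BBH would give nontrivial circuits for Circuit-SAT. They conjectured that BBH is false if and only if Circuit-SAT is easy.
- Chapman and Williams [CW] derived versions of BBH for other classes of codes and algorithms from lower bounds. Earlier analogues of Rice's theorem concerned counting properties [BS, HR00].
- Royer [Roy] showed that a polynomial-time analogue of the Kreisel–Lacombe–Shoenfield theorem fails if $\mathsf P=\mathsf{NP}$.

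To my knowledge, no counterexample to BBH was known under any generally believed assumption.

### New results

We use two standard assumptions.

- **(OWF)** There is a one-way function secure against polynomial-size circuits.
- **(HARD)** For some $\varepsilon>0$, some language in $\mathsf E=\mathsf{DTIME}(2^{O(n)})$ requires circuits of size $2^{\varepsilon n}$ for all large $n$.

**Theorem 1.** Assume (OWF). There are a set $F$ of Boolean functions and a probabilistic polynomial-time algorithm $\mathrm{Gen}(1^\lambda,b)$, which outputs circuits whose size and input length depend only on $\lambda$, with the following properties.

1. $L_F\in\mathsf{P/poly}$. If (HARD) also holds, $F$ can be chosen so that $L_F\in\mathsf P$.
2. For all large $\lambda$, every output $C$ of $\mathrm{Gen}(1^\lambda,b)$ satisfies $[C]\in F\iff b=1$.
3. For every nonuniform probabilistic polynomial-time oracle algorithm $S$, a uniform bit $b$ and $C\leftarrow\mathrm{Gen}(1^\lambda,b)$,
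$$\Pr[S^{[C]}(1^\lambda)=b]\le \tfrac12+\lambda^{-\omega(1)}.$$

**Corollary.** Under (OWF), the nonuniform BBH is false. Under (OWF) and (HARD), BBH is false.

Since (OWF) implies $\mathsf{NP}\not\subseteq\mathsf{P/poly}$, BBH then fails although Circuit-SAT has no polynomial-size circuits.

The separation also holds for ordinary programs with unknown running times.

**Theorem 2.** Assume (OWF) and (HARD), and let $F$ be the property constructed for Theorem 1. There is a deterministic algorithm that takes $1^n$ and any Turing machine $P$ computing a function $f:\{0,1\}^n\to\{0,1\}$, and decides whether $f\in F$. It runs in time $\mathrm{poly}(n,|P|,\tau)$, where $\tau$ is the maximum running time of $P$ on $n$-bit inputs. It is not told $\tau$. No bounded-error algorithm with only oracle access to $f$ achieves such a time bound, even if it is told $|P|$ and $\tau$.

### Method and credit

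A total property must be decided consistently on all circuits, including those for malformed or partly corrupted functions. Two ingredients make this possible.

The first (§3) converts a randomized test of a function into an exact, efficiently decidable property of that function. It leaves no gap between passing and failing. It is similar in spirit to Hoyrup's decidable properties of subrecursive functions [Hoy].

The second (§§4–6) is a randomized test with an unconditional extraction guarantee. Every function that usually passes the test determines a bit, and every circuit for that function, of any size, reveals the bit. Yet some functions that always pass hide their bit from oracle access.

The second ingredient builds on known ideas:

- the self-referential trapdoor of [CGH, Bar], used as an alternative witness as in [FLS];
- non-black-box extraction from resettable provers [BGGL, BP];
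- signatures in place of collision-resistant hashing [CPS];
- step-by-step certification by a signing oracle [CT];
- the colouring protocol [GMW], the Fiat–Shamir transform [FS], and the commitments of [Nao, HM].

The proofs rely only on the results stated in §2.

## 2. Standard tools

Circuits consist of fan-in-two NAND gates. Size counts all nodes, including inputs. "Distance" means total variation distance. The parameter $\lambda$ is always sufficiently large.

**Cryptography.** Under (OWF), the following exist with security against polynomial-size circuits:

- a pseudorandom generator $G:\{0,1\}^\lambda\to\{0,1\}^{3\lambda}$ [HILL];
- pseudorandom functions with any polynomial input and output lengths [GGM];
- a stateless signature scheme that is existentially unforgeable under adaptive chosen-message attack, with perfect correctness and deterministic verification [Rom; Gol, §6.4].

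Following Naor [Nao], a *commitment under* $R\in\{0,1\}^{3\lambda}$ to a bit $b$ is a string $G(s)\oplus bR$. The pair $(b,s)$ *opens* it. Call $R$ *binding* if it is not of the form $G(s)\oplus G(s')$. All but a $2^{-\lambda}$ fraction of strings $R$ are binding. Under a binding $R$, no string opens to both bits.

**Samples.** For $g:\{0,1\}^r\to\{0,1\}$, let $\mu(g)$ be its mean. Fix lists $Z_m\subseteq\{0,1\}^m$ of length $\mathrm{poly}(m)$. For $m\ge r$, let $\mu_m(g)$ be the mean of $g$ over the $r$-bit prefixes of the entries of $Z_m$. We require
$$|\mu_m(g)-\mu(g)|\le 1/m\quad\text{whenever $g$ has a circuit of size at most $m$.}\tag{1}$$
Such lists exist by Hoeffding's inequality and a union bound. Under (HARD), they can be chosen to be computable in time $\mathrm{poly}(m)$ [IW]. This is our only use of (HARD).

**Leftover hash lemma** [DORS, §2]. Let $H:\{0,1\}^K\to\{0,1\}^\lambda$ be any function. Let $\rho\in\mathbb F_2^K$, $A\in\mathbb F_2^{k\times K}$ and $U\in\mathbb F_2^k$ be independent and uniform. Then $(H(\rho),A,A\rho)$ is within distance $\frac12\sqrt{2^{k+\lambda-K}}$ of $(H(\rho),A,U)$.

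**Reduction to colouring.** Consider a polynomial-time relation whose statements and witnesses have fixed polynomial lengths. The standard NP-completeness reduction maps each statement to a loopless graph. In polynomial time, a witness can be converted into a proper 3-colouring, and any proper 3-colouring into a witness. We pad so that the numbers of vertices and listed edges depend only on $\lambda$, and the latter is a power of two. Edges may be repeated.

## 3. An extensional upper bound on density

Estimating $\mu([C])$ by $\mu_{|C|}([C])$ can give different answers for equivalent circuits. The following quantity depends only on the function.

For $g:\{0,1\}^r\to\{0,1\}$ and a power of two $m_0\ge r$, define
$$\nu(g)=\sup_{m\in\{m_0,\,2m_0,\,4m_0,\dots\}}\Big(\mu_m(g)+\frac3m\Big).$$
It is monotone in $g$, and the zero function has $\nu(0)=3/m_0$.

**Lemma 3.** We have $\nu(g)\ge\mu(g)$. If $g$ has a circuit of size at most $m^*$, where $m^*\ge m_0$ is a power of two, then the supremum is attained at some $m\le m^*$.

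*Proof.* By (1), $\nu(g)\ge\mu_{m^*}(g)+3/m^*\ge\mu(g)$. For $m\ge2m^*$, two applications of (1) give
$$\mu_m(g)+\frac3m\le\mu(g)+\frac4m\le\mu(g)+\frac2{m^*}\le\mu_{m^*}(g)+\frac3{m^*}.\qquad\blacksquare$$

Thus, given the lists $Z_m$, the number $\nu(g)$ is computable *exactly* from any circuit for $g$, in time polynomial in its size and $m_0$.

## 4. Boxes and the test

A *box* is an arbitrary function $f:\{0,1\}^{n(\lambda)}\to\{0,1\}$. We read it as eight deterministic procedures. Bit $i$ of a procedure's answer is the value of $f$ at a fixed encoding of (procedure, argument, $i$). The symbols in this table are defined below.

| Procedure | Format of the answer |
|---|---|
| $\mathrm{Key}()$ | a verification key $vk$ |
| $H(w)$, for $w$ of length $\lambda$, $K$ or $\ell$ | $\lambda$ bits |
| $\mathrm{Cert}(w)$, for the same $w$ | a signature |
| $\mathrm{Chal}(x,c)$ | an element of $\{1,\dots,M\}^T$ |
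| $\mathrm{Stamp}(t,\pi)$ | a signature |
| $\mathrm{Lock}(R)$, for $R\in\{0,1\}^{3\lambda}$ | $3\lambda$ bits |
| $\mathrm{Board}(\kappa)$ | $2N'$ strings of $3\lambda$ bits |
| $\mathrm{Open}(\kappa,e,\pi)$ | four bits and four $\lambda$-bit seeds |

Until §6, nothing is assumed about the answers except their lengths. A signature is *valid* if it verifies under $vk=\mathrm{Key}()$.

Informally, Lock commits to a bit. Board and Open prove that these commitments agree, revealing one edge of a colouring per session. A user who has a circuit for $H$ will be able to open every edge.

### 4.1 Locks and sessions

Let $\mathrm{val}(R)=b$ if $R$ is binding and $\mathrm{Lock}(R)$ opens to $b$ under $R$. Otherwise leave it undefined. Put
$$p_b(f)=\Pr_R[\mathrm{val}(R)=b].$$

Apply the colouring reduction to the following statement about the four strings $R,R',\mathrm{Lock}(R),\mathrm{Lock}(R')$:
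$$\exists\, b,s,s':\quad \mathrm{Lock}(R)=G(s)\oplus bR\ \text{ and }\ \mathrm{Lock}(R')=G(s')\oplus bR'.\tag{2}$$
This gives a graph $\Delta(R,R')$ with $N'$ vertices and $M'$ edges.

A *session* is a tuple $\kappa=(u,R,R',Q)$, where $u\in\{0,1\}^\lambda$ and $R,R',Q\in\{0,1\}^{3\lambda}$. We read $\mathrm{Board}(\kappa)$ as commitments under $Q$ to a two-bit colour for each vertex of $\Delta(R,R')$. An answer $\mathrm{Open}(\kappa,e,\pi)$ is *correct* if it opens the commitments at the two ends of edge number $e$ to two distinct legal colours.

### 4.2 Names

A *message* is a string of $k=2\lambda^2$ bits. Fix distinct encodings of the following expressions as messages:
$$\mathsf{Nil},\quad \mathsf{Col}(j),\quad \mathsf{Edge}(e),\quad \mathsf{In}(i),\quad \mathsf{Nand}(d_1,d_2),\quad \mathsf{Out}(d_1,\dots,d_\lambda),\quad \mathsf{Val}(d,a,v).$$
Here $j\le3$, $e\le M'$, $i\le\lambda$, and $v$ is a bit. The strings $a,d,d_i$ have $\lambda$ bits. All tuples are encoded with their components as contiguous blocks. The intended meaning of $\mathsf{Val}(d,a,v)$ is that the circuit node named $d$ has value $v$ on input $a$.

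Put $K=k+3\lambda$ and $\ell=\lambda+kK+k$. To *draw a name* $u$ for a message $\varphi$, choose uniform $\rho\in\mathbb F_2^K$ and $A\in\mathbb F_2^{k\times K}$, and compute
$$z=(H(\rho),A,A\rho\oplus\varphi),\qquad u=H(z).$$
The pair $(\rho,A)$ is a *raw opening* of $u$ to $\varphi$. By the leftover hash lemma, for every box,
$$\text{the distributions of $z$, and hence of $u$, for any two messages are within }2^{-\lambda}.\tag{3}$$

A *certified opening* of $u$ to $\varphi$ consists of $\rho$, $A$, a $\lambda$-bit string $h$, and valid signatures on
$$(\mathsf{hash},\rho,h)\quad\text{and}\quad(\mathsf{hash},(h,A,A\rho\oplus\varphi),u).$$
It can be checked from $vk$ alone.

To *certify* a name just drawn, call $\mathrm{Cert}(w)$ for $w=\rho,z,u$. Certification *succeeds* if each answer is a valid signature on $(\mathsf{hash},w,H(w))$. It then supplies a certified opening of $u$ and a signature on $(\mathsf{hash},u,H(u))$.

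### 4.3 Tickets and statements

A *ticket* for $\varphi$ consists of a $\lambda$-bit string $t$, a certified opening of $t$ to $\varphi$, and a valid signature on $(\mathsf{stamp},t)$.

The message $\mathsf{Nil}$ has the empty *justification*. A justification of $\mathsf{Val}(d,a,v)$ is one of the following:

- a certified opening of $d$ to some $\mathsf{In}(i)$ with $a_i=v$;
- a certified opening of $d$ to some $\mathsf{Nand}(d_1,d_2)$, together with tickets for $\mathsf{Val}(d_1,a,v_1)$ and $\mathsf{Val}(d_2,a,v_2)$, where $v=\neg(v_1\wedge v_2)$.

No other message has a justification.

A *diagonal certificate* for $u$ consists of:

- a certified opening of $u$ to some $\mathsf{Out}(d_1,\dots,d_\lambda)$;
- a $\lambda$-bit string $h$ and a valid signature on $(\mathsf{hash},u,h)$;
- tickets for $\mathsf{Val}(d_i,u,h_i)$, for $i=1,\dots,\lambda$.

It asserts that the circuit named $u$, run on its own name, outputs $H(u)$.

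There are two kinds of *statement*.

- A witness for $\mathsf{Just}(t)$ is a message $\varphi$, a certified opening of $t$ to $\varphi$, and a justification of $\varphi$.
- A witness for $\mathsf{Ask}(u,e)$ is either a certified opening of $u$ to $\mathsf{Edge}(e)$, or a diagonal certificate for $u$.

A ticket does not contain a justification. Hence all witnesses have length bounded by a fixed polynomial in $\lambda$, and they can be checked from $vk$ without calling the box. The colouring reduction maps $vk$ and a statement $x$ to a graph $\Gamma_x$ with $N$ vertices and $M$ edges.

### 4.4 Proofs

Put $T=\lambda M$. To *prove* $x$ from a witness, convert the witness into a proper colouring of $\Gamma_x$ and proceed as follows.

1. Make $T$ copies of the colouring, and permute the three colours independently in each. Select each permutation by reducing a random $\lambda$-bit integer modulo 6. This is within $3\cdot2^{-\lambda}$ of uniform.
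2. For each copy $i$ and vertex $\gamma$, draw a name $c_{i,\gamma}$ for $\mathsf{Col}(j)$, where $j$ is the colour of $\gamma$ in that copy. Let $c$ be the array of names.
3. Let $(e_1,\dots,e_T)=\mathrm{Chal}(x,c)$. The proof $\pi$ consists of $c$ and, for each $i$, the colours and raw openings at the two ends of edge $e_i$ in copy $i$.

A string $\pi$ of this format is *accepted* for $x$ if, for each $i$, it opens the ends of edge $e_i$ in copy $i$ to distinct colours. This is checked by calling Chal and $H$. A proof generated from a witness is always accepted.

The lengths are fixed without circularity in the following order: $N',M'$; then $k,K,\ell$; signatures; witnesses; $N,M,T$; and proofs. Finally, take $n(\lambda)$ to be a sufficiently large fixed power of $\lambda$. Set
$$\delta=TM(N+6)2^{-\lambda},\qquad \eta=\frac1{100M'}.$$
Fix $\lambda_0\ge10$ such that, for all $\lambda\ge\lambda_0$, the encodings fit and $\delta\le\eta$.

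### 4.5 The test

The test performs all the following trials with independent coins.

- **Trial 0.** Draw a name $t$ for $\mathsf{Nil}$ and certify it. Use the certified opening to generate a proof $\pi$ of $\mathsf{Just}(t)$. Check that $\mathrm{Stamp}(t,\pi)$ is a valid signature on $(\mathsf{stamp},t)$.
- **Trial $e$, for $1\le e\le M'$.** Draw a name $u$ for $\mathsf{Edge}(e)$ and certify it. Use the certified opening to generate a proof $\pi$ of $\mathsf{Ask}(u,e)$. Choose uniform $R,R',Q$, and check that $\mathrm{Open}((u,R,R',Q),e,\pi)$ is correct.

The test *fails* if any certification or check fails. It takes time $\mathrm{poly}(\lambda)$ and uses a fixed number $r=r(\lambda)$ of coins. Let $g_f:\{0,1\}^r\to\{0,1\}$ indicate failure. Call $f$ *sound* if $\mu(g_f)\le\eta$.

## 5. Every circuit for a sound box reveals its bit

This section uses no hardness assumption.

**Lemma 4.** For every box and statement $x$, the proofs generated from any two witnesses for $x$ are within distance $\delta$.

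*Proof.* Let $\chi,\chi'$ be the two colourings. Switch the $T$ copies from $\chi$ to $\chi'$ one at a time. When switching copy $i$, fix the coins of all other copies.

For a fixed edge $e$, let $V_e(\chi)$ consist of all the names in copy $i$, together with the colours and raw openings at the ends of $e$. Under an exactly uniform permutation, those two colours form a uniform ordered pair of distinct colours, for both $\chi$ and $\chi'$. Couple these pairs to be equal, and apply (3) at every other vertex. Including the error in sampling permutations, $V_e(\chi)$ and $V_e(\chi')$ are within $(N+6)2^{-\lambda}$.

The challenge $e_i$ is a function of the names in copy $i$. On the event $e_i=e$, the whole proof is a function of $V_e$. Summing over the $M$ values of $e$ bounds the effect of one switch by $M(N+6)2^{-\lambda}$. There are $T$ switches. ∎

The next lemma shows that a box which answers the test's requests must also answer requests that the test could never generate.

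**Lemma 5.** Fix a box, a map $u\mapsto x(u)$ from names to statements, and a randomized check on pairs $(u,\pi)$. For $j=0,1$, let Experiment $j$ have the following form:

1. Draw a name $u$ for a fixed message $\varphi_j$.
2. By an arbitrary process, either give up or produce a witness for $x(u)$.
3. If a witness was produced, generate a proof $\pi$ from it and run the check, both with fresh coins.

Then
$$\Pr[\text{Experiment 1 reaches the check and fails it}]\le\Pr[\text{Experiment 0 gives up or fails the check}]+2\delta.$$

*Proof.* Let $\beta(u)$ be the minimum, over witnesses for $x(u)$, of the probability that step 3 fails. Put $\beta(u)=0$ if there is no witness.

Conditioned on $u$, the event on the right has probability at least $\beta(u)$. By Lemma 4, the event on the left has conditional probability at most $\beta(u)+\delta$. By (3), the expectations of $\beta(u)$ in the two experiments differ by at most $\delta$. ∎

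**Proposition 6.** Every sound box $f$ has a bit $b(f)$ with $p_{b(f)}(f)\ge0.9$. There is a probabilistic polynomial-time algorithm Ext that, given any circuit $C$ for any sound box $f$, outputs $b(f)$ with probability at least $0.8$.

*Proof.* We first establish two facts about a sound box.

**(a)** *For any message, certification of a freshly drawn name fails with probability at most $3\eta$.*

For $\mathsf{Nil}$, the probability is at most $\eta$, by Trial 0. Failure at $\rho$ does not depend on the message. Failure at $z$ or at $u=H(z)$ is an event determined by $z$, so by (3) it has probability at most $\eta+\delta$. The total is at most $3\eta$.

**(b)** *Given a justification of $\varphi$, one attempt produces a ticket for $\varphi$ with probability at least $1/2$, and success can be recognized.*

Draw and certify a name $t$ for $\varphi$, prove $\mathsf{Just}(t)$, and call Stamp. Certification fails with probability at most $3\eta$. By Lemma 5, with Trial 0 as Experiment 0, the attempt reaches Stamp and receives an invalid signature with probability at most $\eta+2\delta$. The total is at most $6\eta<1/2$.

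**The algorithm.** Ext uses $C$ to answer all calls to the box. From $\lambda$ copies of $C$, it builds a NAND circuit $D$ with $\lambda$ inputs and $\lambda$ outputs that computes $H$ on $\lambda$-bit strings. Any constants needed are built from an input wire. It chooses uniform $R,R',Q$, to be used in step 4.

1. Visit the nodes $\xi$ of $D$ in topological order, and obtain a name $d_\xi$ with a certified opening for each. The message is $\mathsf{In}(i)$ if $\xi$ is input $i$. It is $\mathsf{Nand}(d_{\xi_1},d_{\xi_2})$ if $\xi$ is a gate with predecessors $\xi_1,\xi_2$. Retry when certification fails.
2. Draw and certify a name $u$ for $\mathsf{Out}(d_{o_1},\dots,d_{o_\lambda})$, where the $o_i$ are the output nodes. Do this once, and give up if certification fails.
3. Compute the value $v_\xi$ of every node on input $u$. In topological order, use (b) to obtain a ticket for $\mathsf{Val}(d_\xi,u,v_\xi)$, retrying on failure. Step 1 and the earlier tickets supply the justification. Since $D(u)=H(u)$, Ext now holds a diagonal certificate for $u$.
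4. Put $\kappa=(u,R,R',Q)$. For every $e\le M'$, generate a proof $\pi_e$ of $\mathsf{Ask}(u,e)$ from that certificate and call $\mathrm{Open}(\kappa,e,\pi_e)$. Give up unless all the answers are correct and assign consistent colours.
5. The answers give a proper colouring of $\Delta(R,R')$, with isolated vertices coloured arbitrarily. Convert it into a witness $(b,s,s')$ for (2), and output $b$.

In steps 1 and 3, Ext gives up after $\lceil\log_2(200|D|)\rceil$ unsuccessful attempts at any one node. On giving up it outputs 0. Its running time is polynomial in $|C|$.

**Analysis.** By (a) and (b), steps 1 and 3 give up with total probability at most $0.01$. Step 2 gives up with probability at most $3\eta\le0.03$.

Condition on a successful outcome of step 1, and fix $e$. Apply Lemma 5 with Trial $e$ as Experiment 0. Experiment 1 consists of steps 2 and 3 and the call for $e$ in step 4. The strings $R,R',Q$ are the coins of the check. The probability of reaching this call and receiving an incorrect answer is at most $\eta+2\delta\le3\eta$. Summing over $e$ gives at most $0.03$.

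Finally, $R,R',Q$ are all binding except with probability $3\cdot2^{-\lambda}<0.01$. When $Q$ is binding, correct answers assign consistent colours.

Thus, with probability at least $0.9$, the output equals both $\mathrm{val}(R)$ and $\mathrm{val}(R')$. As $R$ and $R'$ are independent,
$$0.9\le p_0(f)^2+p_1(f)^2\le\max\{p_0(f),p_1(f)\}.$$
This defines $b(f)$. The output equals $\mathrm{val}(R)$ with probability at least $0.9$, and $\mathrm{val}(R)=b(f)$ with probability at least $0.9$. Hence the output is $b(f)$ with probability at least $0.8$. ∎

## 6. Boxes that hide their bit

An *honest box for $b$* is specified by a signature key pair $(sk,vk)$ and a pseudorandom function key. On disjoint parts of its domain, the pseudorandom function supplies:

- the values of $H$ and Chal;
- signing coins for each signed string;
- a seed $s_R$ for each $R$;
- a colour permutation, selected as in §4.4, and $2N'$ seeds for each session.

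The remaining procedures are as follows.

- $\mathrm{Key}()$ returns $vk$.
- $\mathrm{Cert}(w)$ signs $(\mathsf{hash},w,H(w))$.
- $\mathrm{Stamp}(t,\pi)$ signs $(\mathsf{stamp},t)$ if $\pi$ is accepted for $\mathsf{Just}(t)$.
- $\mathrm{Lock}(R)$ returns $G(s_R)\oplus bR$.
- $\mathrm{Board}(u,R,R',Q)$ colours $\Delta(R,R')$ using the witness $(b,s_R,s_{R'})$. It applies the session's permutation and commits to the colours under $Q$, using the session's seeds.
- $\mathrm{Open}(\kappa,e,\pi)$, for $\kappa=(u,R,R',Q)$, opens the ends of edge $e$ on $\mathrm{Board}(\kappa)$ if $\pi$ is accepted for $\mathsf{Ask}(u,e)$.

Rejected and malformed requests are answered with zeros. The algorithm $\mathrm{Gen}(1^\lambda,b)$ samples the keys and outputs a circuit for this box, padded to a fixed polynomial size.

Honest signatures are always valid, proofs generated from witnesses are always accepted, and honest boards commit to proper colourings. So every honest box $f$ for $b$ satisfies
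$$g_f\equiv0,\qquad p_b(f)\ge1-2^{-\lambda}.\tag{4}$$

**Proposition 7.** Assume (OWF). Random honest boxes for 0 and for 1 are indistinguishable to nonuniform polynomial-time oracle algorithms.

*Proof.* Fix such an algorithm $S$ and a bit $b$. We may give $S$ the whole answer to each procedure call. We modify the experiment in steps, each changing the output distribution of $S$ negligibly, until it no longer depends on $b$.

**Game 1.** Replace the pseudorandom function by a random function, sampled lazily. The change is negligible by pseudorandomness.

We show that in Game 1 each session allows only one edge to be opened, and that this edge is determined when the session first appears.

*Decoding names.* The *table* is the list of pairs $(w,H(w))$ sampled so far. It includes evaluations made inside Cert, Stamp and Open. If it contains $((h,A,y),u)$ and $(\rho,h)$, with arguments of lengths $\ell$ and $K$, put
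$$\mathrm{dec}(u)=y\oplus A\rho,$$
using the earliest matching entries. Otherwise put $\mathrm{dec}(u)=\bot$.

We *mark* $\lambda$-bit strings by three rules.

- At the start of every call by $S$, and of every evaluation of $H$, mark all contiguous $\lambda$-bit substrings of the argument.
- Before sampling $H(h,A,y)$, also mark all such substrings of $y\oplus A\rho$, for each table entry $(\rho,h)$ with $|\rho|=K$.
- After sampling a value of $H$, mark that value.

We define four bad events. The analysis stops when the first of them occurs.

**$E_1$: a newly sampled value of $H$ is already marked.** There are polynomially many samples and marked strings, so this has probability at most $\mathrm{poly}(\lambda)2^{-\lambda}$.

Until $E_1$ occurs, the table is injective, and $\mathrm{dec}(u)$ never changes after $u$ is first marked. Indeed, if $u$ is first marked other than as a sampled value, it never acquires a preimage. If it is first marked as a sampled value, it never acquires a second preimage. When its preimage is $(h,A,y)$, the string $h$ was already marked, so an entry $(\rho,h)$ either exists already or never appears. Moreover, if $\mathrm{dec}(u)\ne\bot$, every $\lambda$-bit substring of $\mathrm{dec}(u)$ was marked before $u$.

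For marked $d$ and any $a\in\{0,1\}^\lambda$, we can therefore define, by recursion on the time of marking,
$$\mathrm{ev}(d,a)=\begin{cases}a_i&\text{if }\mathrm{dec}(d)=\mathsf{In}(i),\\ \neg(\mathrm{ev}(d_1,a)\wedge\mathrm{ev}(d_2,a))&\text{if }\mathrm{dec}(d)=\mathsf{Nand}(d_1,d_2)\text{ and both values are defined.}\end{cases}$$
Otherwise $\mathrm{ev}(d,a)$ is undefined. The partial function $\mathrm{ev}(d,\cdot)$ is fixed once $d$ is marked.

**$E_2$: for some $u$ with $\mathrm{dec}(u)=\mathsf{Out}(d_1,\dots,d_\lambda)$, the newly sampled $H(u)$ equals $(\mathrm{ev}(d_i,u))_{i\le\lambda}$.** The string $u$ is marked before $H(u)$ is sampled, so the predicted value is already fixed. Each sample causes $E_2$ with probability at most $2^{-\lambda}$.

Given $x$ and an array $c$, call an edge of $\Gamma_x$ *good in copy $i$* if the names at its ends in that copy decode to distinct colours.

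**$E_3$: for a newly sampled $\mathrm{Chal}(x,c)=(e_1,\dots,e_T)$, every copy has an edge that is not good, yet each $e_i$ is good in copy $i$.** The entries of $c$ are marked before the challenge is sampled, so goodness is already fixed. Each sample causes $E_3$ with probability at most $(1-1/M)^T\le2^{-\lambda}$.

Suppose Stamp or Open accepts a proof $\pi$ before any of these events. Checking the raw openings puts the relevant entries in the table, so every challenged edge is good. Since $E_3$ has not occurred, some copy has only good edges. Decode the first such copy, and convert its colouring into a witness $w_\pi$. This takes polynomial time given the table.

**$E_4$: one of the valid signatures required in $w_\pi$ is on a string that was not signed before the call submitting $\pi$.** A forger can simulate Game 1 using a signing oracle, caching its answers, and can compute each $w_\pi$. By unforgeability, $E_4$ has negligible probability.

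**Claim.** As long as no bad event occurs:

1. whenever $(\mathsf{stamp},t)$ is signed and $\mathrm{dec}(t)=\mathsf{Val}(d,a,v)$, we have $\mathrm{ev}(d,a)=v$;
2. whenever Open accepts a proof of $\mathsf{Ask}(u,e)$, we have $\mathrm{dec}(u)=\mathsf{Edge}(e)$.

*Proof of the claim.* The string $(\mathsf{hash},w,h)$ is signed only when $(w,h)$ is in the table. So whenever $w_\pi$ contains a certified opening of a name to $\varphi$, that name decodes to $\varphi$.

We prove (1) by induction over the accepted calls to Stamp. Every ticket in $w_\pi$ was stamped earlier. By the induction hypothesis, a ticket for $\mathsf{Val}(d_j,a,v_j)$ implies $\mathrm{ev}(d_j,a)=v_j$. The witness justifies $\mathrm{dec}(t)$, and the two rules for justifying a $\mathsf{Val}$ message are exactly the clauses defining ev. This gives (1).

For (2), suppose $w_\pi$ is a diagonal certificate for $u$. Then $\mathrm{dec}(u)=\mathsf{Out}(d_1,\dots,d_\lambda)$ and $(u,h)$ is in the table. By (1), $\mathrm{ev}(d_i,u)=h_i$ for all $i$. So $E_2$ occurred when $H(u)$ was sampled, a contradiction. Hence $w_\pi$ is a certified opening of $u$ to $\mathsf{Edge}(e)$. This proves the claim.

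**Game 2.** When a session $\kappa=(u,R,R',Q)$ first appears in a call, compute $\mathrm{dec}(u)$ before sampling the session's coins. If it is $\mathsf{Edge}(e)$, set $e_\kappa=e$. Otherwise leave $e_\kappa$ undefined. Open checks proofs as before, but also answers with zeros unless $e=e_\kappa$.

The name $u$ is marked by the time $e_\kappa$ is set. By the claim and the stability of dec, Games 1 and 2 are identical unless a bad event occurs.

**Game 3.** In each session, replace the commitments at all vertices other than the ends of $e_\kappa$ by independent uniform strings. Replace all of them if $e_\kappa$ is undefined.

In Game 2, the seeds of these commitments are fresh and are used only as inputs to $G$. The game runs in polynomial time and involves polynomially many such seeds. The change is therefore negligible by pseudorandomness of $G$.

**Game 4.** Choose the colours at the ends of $e_\kappa$ as a uniform ordered pair of distinct colours, without using the witness.

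In Game 3, these two colours were the only use of the session's permutation. So this changes the distribution by at most $3\cdot2^{-\lambda}$ per session.

**Game 5.** Now $b$ and the seeds $s_R$ occur only in the answers $\mathrm{Lock}(R)=G(s_R)\oplus bR$. Replace these answers by independent uniform strings, one for each $R$ used. The change is negligible by pseudorandomness of $G$.

Game 5 does not depend on $b$. ∎

## 7. Proofs of the theorems

For each $\lambda$, define $\nu$ using the least power of two $m_0\ge\max\{r,3/\eta\}$. The property is
$$\boxed{F=\big\{f:\{0,1\}^{n(\lambda)}\to\{0,1\}\ \big|\ \lambda\ge\lambda_0,\ \ \nu(g_f)\le\eta,\ \ p_1(f)>\tfrac12\big\}.}$$
This definition refers only to the function $f$. Every Boolean function is either in $F$ or outside it, so there is no promise.

### Proof of Theorem 1

Given a circuit $C$, reject unless it has $n(\lambda)$ inputs for some $\lambda\ge\lambda_0$. Put $f=[C]$.

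Substituting $C$ for the oracle in the test gives a circuit for $g_f$ of size $\mathrm{poly}(|C|)$. Compute $\nu(g_f)$ exactly by Lemma 3, and reject if it exceeds $\eta$.

Otherwise $\mu(g_f)\le\nu(g_f)\le\eta$, so $f$ is sound. By Proposition 6, $f\in F$ exactly when $b(f)=1$. The probability that $\mathrm{Ext}(C)$ outputs 1 is at least $0.8$ if $f\in F$, and at most $0.2$ otherwise. Write $\mathrm{Ext}(C)$ as a circuit in its coins and use (1) to estimate this probability within $0.1$. Accept if the estimate exceeds $1/2$.

This algorithm is correct on every circuit. It runs in deterministic polynomial time given the lists $Z_m$ for $m\le\mathrm{poly}(|C|)$. The lists can be supplied as advice, or computed under (HARD). This proves part 1.

For an honest box, (4) gives $\nu(g_f)=3/m_0\le\eta$, and $p_1(f)>1/2$ exactly when $b=1$. This proves part 2. Part 3 is Proposition 7. ∎

The corollary follows because a black-box algorithm for $F$ would recover $b$ with probability at least $2/3$. The size and input length that it receives depend only on $\lambda$.

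### Proof of Theorem 2

Reject unless $n=n(\lambda)$ for some $\lambda\ge\lambda_0$. For $B=1,2,4,\dots$, say that an input *times out* if $P$ takes more than $B$ steps on it. Let $f_B$ be 0 on those inputs and agree with $f$ elsewhere.

Let $g^B$ indicate that the test, run on $f_B$, fails or makes a query that times out. Then
$$g_f\le g^B\quad\text{and}\quad g_{f_B}\le g^B$$
pointwise. In time $\mathrm{poly}(n,|P|,B)$ we can build circuits for $f_B$ and $g^B$. Let $m^*$ be the least power of two that is at least $m_0$ and at least the size of the circuit for $g^B$.

Run the test on the samples from $Z_{m_0},Z_{2m_0},\dots,Z_{m^*}$. If any query times out, double $B$ and start again. This process stops no later than the first $B\ge\tau$.

When it stops, $g_f$ and $g^B$ agree on all these samples. Monotonicity and Lemma 3 give
$$\nu(g_f)\le\nu(g^B)=\max_{m\in\{m_0,2m_0,\dots,m^*\}}\Big(\mu_m(g_f)+\frac3m\Big)\le\nu(g_f).$$
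So we have computed $\nu(g_f)$. Reject if it exceeds $\eta$.

Otherwise $\mu(g^B)\le\eta$, so both $f$ and $f_B$ are sound. A passing run of the test evaluates $\mathrm{Lock}(R)$ at the uniform string $R$ of Trial 1. Hence the Lock procedures of $f$ and $f_B$ agree on at least a $1-\eta$ fraction of strings $R$. Proposition 6 then gives $b(f)=b(f_B)$. Compute this bit from the circuit for $f_B$, as in the proof of Theorem 1.

For the lower bound, let $P$ evaluate a hard-wired output of Gen. Pad these machines so that their length and running time are fixed polynomials in $\lambda$. A black-box algorithm with the stated time bound would contradict parts 2 and 3 of Theorem 1. ∎

## 8. Scope of the result

The refutation is conditional. Its cryptographic assumption is the one Barak et al. used for the promise version. I do not know whether (HARD) can be removed from the uniform statement.

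The nonuniform BBH is now false both when one-way functions exist and when $\mathsf{NP}\subseteq\mathsf{P/poly}$, where satisfiability is a counterexample. It could therefore hold only if NP is hard and one-way functions do not exist.

The separation concerns running time, as the original conjecture does. An algorithm with unlimited time can decide $F$ from a size bound and polynomially many queries: it computes $\nu(g_f)$ and opens a random lock by exhaustive search. The weaker hypothesis that bounds only the number of queries is not settled here.
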